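\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=2.5cm]{geometry}
\usepackage[colorlinks=true]{hyperref}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\av}{\mathsf{P}}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}

\title{\textsc{The sandpile threshold on regular trees\\ and random regular graphs}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Put an independent Poisson number of chips on each vertex of a $d$-regular graph, $d\geq3$, and let any vertex holding at least $d$ chips pass one to each neighbor. On the infinite tree, this abelian sandpile stabilizes at low density and explodes at high density. We characterize the two regimes by a Tutte-type equation and show that the critical sandpile explodes. Our main result is that the threshold density of the fixed-energy sandpile on a large random $d$-regular graph converges to the critical density of the tree. This proves for the Bethe lattice, in every degree, the equality of finite- and infinite-volume thresholds that is conjectured for $\Z^2$.
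\end{abstract}

\section{Introduction}

The abelian sandpile \cite{BTW,Dhar} can be run in two ways. In the driven version, chips are added to a finite graph and leave through its boundary, and their density settles at a \emph{stationary} value $\zeta_s$. In the fixed-energy version no chip is lost, and one records the \emph{threshold} density at which the topplings no longer stop. Dickman, Mu\~noz, Vespignani \& Zapperi \cite{DMVZ} proposed that the two densities coincide. Fey, Levine \& Wilson \cite{FLW1,FLW2} disproved this on the complete graph and on some one-dimensional graphs, and gave numerical evidence against it on $\Z^2$. A third density is the \emph{critical} one for the stabilization of i.i.d.\ chips on an infinite graph, see \cite{FMR}, and see \cite{BPS} for the better understood divisible sandpile. The threshold density of large finite graphs is expected to converge to the critical density, but on $\Z^2$ this remains a conjecture, see the introduction of \cite{HJJM}.

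For the \textbf{Bethe lattice}, the closed system used in \cite{FLW2} is the random $d$-regular graph. The simulations there give threshold densities $1.50000$, $2.00041$ and $2.51167$ for $d=3,4,5$, whereas $\zeta_s=d/2$ by Dhar \& Majumdar \cite{DM}. To our knowledge, neither the existence of these limits nor their relation with the infinite tree was known. We establish both, using among other tools a flux equation and a decomposition resembling those with which Aldous, Contat, Curien \& H\'enard \cite{ACCH} located the phase transition for parking on the binary tree.

\paragraph{Sandpiles on the regular tree.} Fix $d\geq3$, put $q=d-1$, and let $\T$ be the $d$-regular tree with root $o$. The initial numbers of chips $\eta(v)$ are independent Poisson variables of mean $\zeta>0$. A vertex with at least $d$ chips is \emph{unstable} and may \emph{topple}, sending one chip to each neighbor. The total number $u(v)$ of topplings at $v$ does not depend on their order and is called the \emph{odometer}. There are two possibilities (Lemma \ref{lem:rough}):
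\begin{itemize}
\item almost surely $u$ is finite everywhere, and we say that the sandpile \textbf{stabilizes};
\item almost surely $u$ is infinite everywhere, and we say that it \textbf{explodes}.
\end{itemize}
Let $\zeta_c=\zeta_c(d)$ be the supremum of the densities at which it stabilizes. Write $[z^{\geq m}]F$ for the sum of the coefficients of order at least $m$ of a series $F$.

\begin{theorem}[Location of the phase transition]\label{thm:location}
The sandpile on $\T$ stabilizes if and only if there are probability generating functions $(F_k:k\geq0)$ such that
\begin{equation}\label{eq:tutte}
[z^{\geq m}]\,F_k(z)=[z^{\geq dm}]\;z^k\,\mathrm e^{\zeta(z-1)}F_{m-1}(z)^{q}\qquad\text{for all }k\geq0,\ m\geq1.
\end{equation}
\end{theorem}

Now let $G_n$ be a uniform simple $d$-regular graph on $n$ vertices, with $dn$ even. Drop chips one by one on independent uniform vertices, and let $\tau_n$ be the number of chips in the first configuration that does not stabilize.

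\begin{theorem}[The threshold of random regular graphs]\label{thm:local}
For every $d\geq3$,
$$\frac{\tau_n}{n}\xrightarrow[n\to\infty]{}\zeta_c(d)\qquad\text{in probability and in mean.}$$
\end{theorem}

Neither bound follows from the local convergence of $G_n$ to $\T$. Below $\zeta_c$, a vanishing proportion of unstable vertices might still set off the whole graph. Above $\zeta_c$, a single vertex that never topples would be enough for $G_n$ to stabilize.

Equation \eqref{eq:tutte} also gives explicit estimates (Lemma \ref{lem:rough} and Section \ref{sec:examples}).
\begin{itemize}
\item \textit{All degrees.} We have $d/2\leq\zeta_c\leq d-1$.
\item \textit{Degrees $d\geq26$.} We have $\zeta_c>d/2$, so the threshold and stationary densities differ.
\item \textit{Large degrees.} We have $\zeta_c\geq q-\sqrt{2q(1+\log q)}$, so that $\zeta_c/\zeta_s\to2$ as $d\to\infty$.
\end{itemize}
We have no closed formula for $\zeta_c$, and we do not decide whether $\zeta_c(3)=3/2$.

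\paragraph{The critical regime.} For parking on the binary tree, the flux is still finite at the critical point \cite{ACCH}. The sandpile behaves in the opposite way.

\begin{theorem}[Explosion at criticality]\label{thm:critical}
The sandpile on $\T$ explodes at density $\zeta_c$.
\end{theorem}

\paragraph{Fully parked clusters and their enumeration.} The method of \cite{ACCH} is to cut the final configuration at its empty vertices and to enumerate the finite clusters in between, using the flux as a catalytic variable. The transition then occurs where a fixed point equation for finitely many unknowns loses its solution.

For the sandpile, the flux out of a subtree is a whole function of the number of chips sent back by the parent. Its one-dimensional marginals nevertheless satisfy the closed equation \eqref{eq:tutte}. The role of the empty vertices is played by those that topple at most $M$ times. The clusters between them are finite, and only finitely many types of edges separate these clusters. Moreover, a set of toppled vertices is essentially a fully parked tree with $d-1$ spots per vertex (Lemma \ref{lem:parked}). Bounding the generating function of such sets by a fixed point argument rules out an explosion of $G_n$ below $\zeta_c$. A weighted norm makes \eqref{eq:tutte} a contraction outside a finite window, which handles the densities $\zeta\geq\zeta_c$. The kernel method of \cite{ACCH} is not used.

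Locality results of this kind are known for bootstrap percolation \cite{BP}, and for message passing with a finite alphabet near a stable fixed point \cite{CLR}. Here a vertex may topple any number of times, and by Theorem \ref{thm:critical} this number diverges as $\zeta\uparrow\zeta_c$. Recursions for avalanches on the Bethe lattice go back to \cite{DM,DSS}. Our edge labels are modeled on those used for the $k$-core in \cite{CCKS}, and the way we count them is that of the star--edge entropy inequality \cite{Bowen,BS}.

\section{Background}

\subsection{Toppling}

Let $G$ be a connected simple $d$-regular graph and write $\Delta g(v)=\sum_{w\sim v}(g(w)-g(v))$. A toppling is \emph{legal} if the vertex is unstable. For a set $A$ of vertices, let $u_A$ be the odometer when only the vertices of $A$ may topple. By the \emph{least action principle} \cite{FLP}, $u_A$ is the smallest function with values in $\{0,1,\dots,\infty\}$ which vanishes outside $A$ and satisfies
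$$\eta(v)+\sum_{w\sim v}u_A(w)\leq d\,u_A(v)+d-1\qquad\text{for }v\in A.$$
It increases with $A$ and with $\eta$, and it converges to $u$ along any exhaustion of $G$. If $u$ is infinite somewhere, it is infinite everywhere. If it is finite, then $\sigma=\eta+\Delta u$ takes values in $\{0,\dots,d-1\}$, and $\min u=0$, since otherwise $u-1$ would be a smaller solution.

Let $e(A)$ be the number of edges with both ends in $A$. The next lemma is the counting argument of Bj\"orner, Lov\'asz \& Shor \cite{BLS}.

\begin{lemma}[Toppled sets are fully parked]\label{lem:parked}
If $A$ is the set of vertices toppled by a finite legal sequence started from a configuration $s\geq0$, then
$$\sum_{v\in A}\big(d-1-s(v)\big)\leq e(A)-|A|.$$
\end{lemma}
\begin{proof}
On an edge inside $A$, the end whose last toppling comes first receives a chip afterwards and keeps it. So $A$ finally holds at least $e(A)$ chips. No chip has entered $A$, and at least one has left through each of its $d|A|-2e(A)$ boundary edges. Hence $\sum_As\geq d|A|-e(A)$.
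\end{proof}

\subsection{Random regular graphs}

In the \emph{configuration model}, each of the $n$ vertices has $d$ numbered half-edges, and these are matched uniformly. The result is simple with probability bounded away from $0$, and it is then distributed as $G_n$. We use the following standard facts, where ``whp'' means with probability tending to $1$.
\begin{itemize}
\item[(F1)] The graph is connected whp. Consider a function of the ball of fixed radius around a vertex and of its chips, with uniformly bounded second moment. Its average over the vertices converges in probability to its expectation on $\T$. See \cite{Wormald} for connectivity and for the scarcity of short cycles.
\item[(F2)] For every $\gamma>0$ there is $\delta_0>0$ such that, whp, $e(A)\leq(1+\gamma)|A|$ for all sets with $|A|\leq\delta_0n$ \cite[Theorem 4.16]{HLW}.
\item[(F3)] Whp every ball of radius $\lfloor\frac15\log_qn\rfloor$ contains at most one cycle \cite[Lemma 2.1]{LS}.
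\item[(F4)] Let $\av g(v)=\frac1d\sum_{w\sim v}g(w)$. If $g:\T\to\mathbb R$ is an automorphism-equivariant function of $\eta$ and $g(o)$ is centered and square integrable, then $\|\av g(o)\|_2\leq\varrho\|g(o)\|_2$, where $\varrho=2\sqrt q/d<1$ \cite{LN,BSV}.
\end{itemize}

\subsection{Rough phase transition}

Let $U_r(v)=u_A(v)$, where $A$ is the ball of radius $r$ around $v$. Then $U_r\uparrow u$.

\begin{lemma}\label{lem:rough}
The sandpile on $\T$ either stabilizes almost surely or explodes almost surely, and $\zeta_c\geq d/2$.
\end{lemma}
\begin{proof}
Stabilization is an invariant event, so its probability is $0$ or $1$. On $G_n$ we have $e(A)\leq d|A|/2$, so by Lemma \ref{lem:parked} at most $\frac2d\sum_v\eta(v)$ vertices ever topple. By (F1), $\P(U_r(o)\geq1)\leq2\zeta/d$ on $\T$ for every $r$. If $\zeta<d/2$, it follows that $u(o)=0$ with positive probability.
\end{proof}

\section{Decomposition into fully parked components}

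\subsection{The flux and Tutte's equation}

Let $v\sim p$, and consider the component of $v$ in $\T$ deprived of the edge $\{v,p\}$. Add $k\geq0$ chips at $v$, and allow only the vertices of this component at distance less than $r$ from $v$ to topple. Let $\varphi^r_{v\to p}(k)$ be the number of topplings at $v$. Thus $\varphi^0=0$, and $\varphi^r$ increases to a limit $\varphi$. If $\varphi^r_1,\dots,\varphi^r_q$ are the independent functions attached to the children of $v$, the least action principle gives
$$\varphi^{r+1}_{v\to p}(k)=\min\Big\{m\geq0:\ \eta(v)+k+\sum_{i=1}^q\varphi_i^r(m)\leq dm+d-1\Big\}.$$
Suppose that the increments of the $\varphi_i^r$ belong to $\{0,1\}$. Then $m\mapsto dm-\sum_i\varphi^r_i(m)$ is strictly increasing, so for $m\geq1$
\begin{equation}\label{eq:phi}
\varphi^{r+1}_{v\to p}(k)\geq m\iff\eta(v)+k+\sum_{i=1}^q\varphi^r_i(m-1)\geq dm.
\end{equation}
This shows that the increments of $\varphi^{r+1}$ belong to $\{0,1\}$ too. By induction, both statements hold for all $r$. The right side of \eqref{eq:phi} involves each $\varphi_i^r$ at a single point, which is why the marginals satisfy a closed equation.

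The net \emph{flux} $f^r(x)=\varphi^r(x)-x$ has increments in $\{-1,0\}$, and \eqref{eq:phi} becomes
\begin{equation}\label{eq:flux}
f^{r+1}_{v\to p}(x)\geq j\iff\eta(v)-q+\sum_{i=1}^qf_i^r(x+j-1)\geq j\qquad(x\geq0,\ x+j\geq1).
\end{equation}
In the same way, with a sum over the $d$ neighbors of $o$,
\begin{equation}\label{eq:root}
U_r(o)>x\iff\eta(o)+\sum_{i=1}^df_i^r(x)\geq d\qquad(x\geq0).
\end{equation}
When $\varphi$ is finite, these relations also hold for $r=\infty$, with $f=\lim f^r$ and $U_\infty=u$. When $u$ is finite, the least action principle also gives $u(v)=\varphi_{v\to p}(u(p))$.

Below, $\eta$ alone denotes a Poisson variable, and $f_1(y),\dots,f_q(y)$ are independent copies of $f(y)$, independent of $\eta$.

\begin{lemma}\label{lem:drift}
Let $f(x)$ be integer random variables, stochastically non-increasing in $x$, such that
\begin{equation}\label{eq:free}
\P(f(x)\geq j)=\P\Big(\eta-q+\sum_{i=1}^qf_i(x+j-1)\geq j\Big)
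\end{equation}
for each $j\in\Z$ and all large $x$. Then $f(x)\to-\infty$ in probability as $x\to+\infty$. If \eqref{eq:free} holds for all $x,j\in\Z$, then also $f(x)\to+\infty$ as $x\to-\infty$.
\end{lemma}
\begin{proof}
In both cases the monotone limit $L$ has the law of $\eta-q+L_1+\dots+L_q$. So $\P(|L|<\infty)$ equals its own $q$th power. If it were $1$, the characteristic function $\psi$ of $L$ would satisfy $|\psi(t)|=|\psi(t)|^q\,|\E\,\mathrm e^{\mathrm it\eta}|$, which is impossible for small $t\neq0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:location}]
If the sandpile stabilizes, then $\varphi_{v\to p}(k)\leq u(v)+k$ is finite, and by \eqref{eq:phi} the laws of the $\varphi(k)$ solve \eqref{eq:tutte}. Conversely, given a solution, induction on $r$ shows that $\varphi^r(k)$ is stochastically dominated by the law with generating function $F_k$. So $\varphi$ is finite, and $f(x)\downarrow-\infty$ by Lemma \ref{lem:drift}. By \eqref{eq:root}, $u(o)$ is finite.
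\end{proof}

\subsection{Decomposition}

In the rest of this section the sandpile on $\T$ stabilizes. Fix an integer $M$, and call an edge \emph{low} if $u\leq M$ at one of its ends. Deleting the low edges splits $\T$ into \emph{blocks}, which are single vertices or components of $\{u>M\}$. Let $B(v)$ be the block of $v$.

\begin{lemma}[Blocks are small]\label{lem:blocks}
The sequence $A(x)=\E\,\mathrm e^{f(x)}$ is summable, and $\E\,u(o)<\infty$. For every $K\geq1$, we have $\E\,K^{|B(o)|}<\infty$ if $M$ is large enough.
\end{lemma}
\begin{proof}
Let $\kappa=\E\,\mathrm e^{\eta-q}$. For $0\leq J\leq x$, relation \eqref{eq:flux} and the monotonicity of the flux give
\begin{equation}\label{eq:moment}
\E\,\mathrm e^{f^{r+1}(x)}\leq\E\,\mathrm e^{\min(f(x),-J)}+\kappa\big(\E\,\mathrm e^{f^r(x-J)}\big)^q.
\end{equation}
Take $J=0$. By Lemma \ref{lem:drift}, $\varepsilon_x=\E\,\mathrm e^{\min(f(x),0)}$ tends to $0$, and $\mathrm e^{f^0(x)}=\mathrm e^{-x}\leq\varepsilon_x$. Once $\kappa(2\varepsilon_x)^q\leq\varepsilon_x$, induction on $r$ yields $A(x)\leq2\varepsilon_x$. So $A(x)\to0$, and all the $A(x)$ are finite because the flux is Lipschitz. Taking now $J=\lfloor x/2\rfloor$, we get $A(x)\leq\mathrm e^{-\lfloor x/2\rfloor}+\frac14A(\lceil x/2\rceil)$ for large $x$. This bounds the partial sums of $A$. By \eqref{eq:root}, $\P(u(o)>x)\leq\E[\mathrm e^\eta]A(x)^d$, so $u(o)$ is integrable.

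Let $W\ni o$ be a subtree with $s$ vertices. If $u>M$ on $W$, then
$$0\leq\sum_{v\in W}\sigma(v)\leq\sum_{v\in W}\eta(v)+\sum_{v\in W,\ w\notin W,\ w\sim v}f_{w\to v}(M).$$
The terms on the right are independent, and the last sum has at least $s$ of them. If $A(M)\leq1$, this event therefore has probability at most $(\E[\mathrm e^\eta]A(M))^s$. There are at most $(\mathrm ed)^s$ choices for $W$, and $A(M)\to0$.
\end{proof}

We next record the information that crosses an edge. The \emph{label} of the oriented edge $(v,w)$ is
$$\ell(v,w)=\Big(u(v),\ u(w),\ \varphi_{v\to w}\big((u(w)-1)_+\big),\ \varphi_{w\to v}\big((u(v)-1)_+\big)\Big).$$
If $\ell(v,w)=\tau$, we write $\tau^*$ for $\ell(w,v)$. Number the neighbors $w_1,\dots,w_d$ of each vertex $v$ independently and uniformly. The \emph{star} of $v$ is
$$S(v)=\big(\eta(v),\ell(v,w_1),\dots,\ell(v,w_d)\big).$$
It determines $\sigma(v)$. We consider only labels and stars of positive probability, and denote these probabilities by $p(\tau)$ and $p(s)$. If $u(v)\leq M$ then $u(w)\leq dM+d-1$, so \textbf{low edges carry only finitely many labels}. Let $H$ denote Shannon entropy.

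\begin{lemma}[Branching property]\label{lem:markov}
Given $\ell(v,w)=\tau$, the stars on the two sides of the edge are independent. If the $i$th label of the star $s$ is $\tau^*$, the conditional probability that $S(w)=s$ and that $v$ is the $i$th neighbor of $w$ is $p(s)/(d\,p(\tau))$. Moreover $H(S)$ and $H(\ell)$ are finite, and
\begin{equation}\label{eq:entropy}
H(S)-H(\eta)\leq\tfrac d2H(\ell).
\end{equation}
\end{lemma}
\begin{proof}
Write $\tau=(k,a,k',a')$. The event
$$\mathcal E=\big\{\varphi_{w\to v}(k)=a,\ \varphi_{w\to v}((k-1)_+)=a'\big\}$$
depends only on the chips on the side of $w$. Call its probability $\pi_k(a,a')$. On $\mathcal E$, relation \eqref{eq:root} shows that the chips on the side of $v$ decide whether $u(v)=k$, and then whether $\ell(v,w)=\tau$. So $\{\ell(v,w)=\tau\}$ is the intersection of two events, one for each side.

For any $x\sim w$, the value $\varphi_{w\to x}((u(x)-1)_+)$ is $u(w)$ or $u(w)-1$. By \eqref{eq:phi}, it is determined by $\eta(w)$, $u(w)$, $u(x)$ and the values $\varphi_{y\to w}((u(w)-1)_+)$ for $y\neq x$. By induction on the distance, the stars on each side are thus functions of $\tau$ and of the chips and numberings on that side. This proves the independence, and the formula follows by symmetry.

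The entropies are finite because $\E\,u(o)<\infty$. A star $s$ with $\eta(o)=h$ and $u(o)=k$ prescribes one event of type $\mathcal E$ in each of the $d$ branches. Together with $\eta(o)=h$, these events determine the star, by \eqref{eq:root} and the previous paragraph. Hence $p(s)=\P(\eta=h)\prod_i\pi_k(a_i,a_i')$. On the other hand $p(\tau)\leq\pi_k(a,a')\,\pi_a(k,k')$. If $I$ is the mean of $-\log\pi_k(a,a')$ under the law of the label, then $H(S)=H(\eta)+dI$ and $H(\ell)\geq2I$.
\end{proof}

\subsection{Enumeration of almost full clusters}

Call $v$ \emph{full} if $\sigma(v)=d-1$. Let $C(v)$ be its connected component of full vertices, which is empty if $v$ is not full.

\begin{lemma}\label{lem:russo}
For almost every $\zeta<\zeta_c$ we have $\E|C(o)|<\infty$.
\end{lemma}
\begin{proof}
Add independent Poisson numbers of chips of mean $h$. If one of them lands in $C(o)$, then $o$ topples at least once more. So $\E\,u(o)$ increases by at least $\E[1-\mathrm e^{-h|C(o)|}]$. The function $\zeta\mapsto\E\,u(o)$ is finite and monotone, hence has a finite derivative almost everywhere. Divide by $h$ and apply Fatou's lemma.
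\end{proof}

We now count finite trees in which nearly all vertices are full. Let $\theta\in(0,1/3]$, and let $\mathcal F$ be a finite set of labels, closed under $\tau\mapsto\tau^*$. Put $\omega(\tau)=\mathrm e^{2\theta}$ for $\tau\in\mathcal F$, and $\omega(\tau)=6\,\mathrm e^{2\theta}$ otherwise. A \emph{pattern} beyond an edge $(v,w)$ with label $\tau$ is built by finitely many choices of the following kinds.
\begin{itemize}
\item \emph{Cut} the edge. This has weight $\theta$.
\item \emph{Keep} the edge and \emph{stop} at $w$. This is allowed only if $w$ is not full, and has weight $\omega(\tau)$.
\item \emph{Keep} the edge, \emph{occupy} $w$, and choose a pattern beyond each of the $q$ other edges out of $w$. This has weight $\omega(\tau)$ if $w$ is full, and $\theta\,\omega(\tau)$ otherwise.
\end{itemize}
Weights are multiplied. Cut edges and occupied vertices that are not full are called \emph{defects}. Let $Z_\tau$ be the expected total weight of all patterns beyond $(v,w)$, given $\ell(v,w)=\tau$.

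\begin{proposition}\label{prop:gf}
If $\E|C(o)|<\infty$, one can choose $\theta$ and $\mathcal F$ so that $\sum_\tau p(\tau)Z_\tau<\infty$.
\end{proposition}
\begin{proof}
Let $z=(z_\tau)$ be indexed by the low labels, with entries in $[0,2]$. Run the construction inside the block of $w$ only. Whenever it reaches a further low edge, say with label $\tau'$, give that edge the weight $z_{\tau'}$ and do not continue beyond it. By induction on the size of the block, the total weight is at most $K^{|B(w)|}$ with $K=25\cdot2^q$. Fix $M$ so that this bound is integrable, by Lemma \ref{lem:blocks}. Let $\Psi_\tau(z)$ be the conditional expectation of the total weight given $\ell(v,w)=\tau$.

Let $\Psi^0$ be the limit of $\Psi$ when $\theta\to0$ and $\mathcal F$ exhausts the labels. In this limit only one choice remains, namely to occupy the full vertices and stop at the others. By Lemma \ref{lem:markov}, $\Psi^0$ restricted to low labels is the offspring generating function of a Bienaym\'e--Galton--Watson process with finitely many types. Its total progeny is at most $1+q|C(w)|$, which has a finite mean given each label. Its mean matrix $Q$ therefore satisfies $y:=\sum_{k\geq0}Q^k\mathbf 1<\infty$, and $Qy=y-\mathbf1$.

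For small $\varepsilon>0$, the vector $z=\mathbf1+\varepsilon y$ thus satisfies $\Psi^0(z)<z\leq2$ in each coordinate. By dominated convergence, $\Psi(z)\leq z$ for some $\theta>0$ and some finite $\mathcal F$. By Lemma \ref{lem:markov}, the vector $(Z_\tau)_{\tau\text{ low}}$ is the increasing limit of the iterates of $\Psi$ started from $0$, so it is at most $z$. For an arbitrary label we then have $Z_\tau\leq\Psi_\tau(z)\leq\E[K^{|B(w)|}\mid\ell(v,w)=\tau]$.
\end{proof}

\section{Stability of Tutte's equation}

\subsection{Reduction to a finite window}

Fix $N\geq0$. An \emph{array} is a family $a(x,j)=\P(f(x)\geq j)$, for $x\geq-N$ and $j\in\Z$, where the $f(x)$ are integer random variables. We call the law of $f(x)$ the \emph{row} $x$, and we always write
$$y=x+j-1.$$
Define $(\mathcal T_\zeta a)(x,j)$ as the right side of \eqref{eq:free} if $y\geq-N$, and as $1$ otherwise. The map $\mathcal T_\zeta$ is monotone. By \eqref{eq:flux}, the arrays $b_r(x,j)=\P(f^r(x+N)\geq j)$ of the sandpile are its iterates, started from $b_0=\mathbf1_{\{y<-N\}}$.

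Given $\lambda>0$ and an integer $M\geq0$, the \emph{window} is the finite set of entries with $|x|\leq M$ and $|y|\leq M$. We use the norm
$$\|D\|=\sum_{x,j}\mathrm w(x,j)|D(x,j)|,\qquad
\mathrm w(x,j)=\begin{cases}\mathrm e^{\lambda j}&\text{if }x>M,\\2q&\text{if }|x|\leq M,\\\mathrm e^{-\lambda j}&\text{if }x<-M.\end{cases}$$

\begin{lemma}[Stability]\label{lem:stability}
For all $\lambda,\zeta_0>0$ there is $\varepsilon>0$ with the following property. Let $\zeta\leq\zeta_0$, let $a$ be an array, and put $\iota=\|(\mathcal T_\zeta a-a)_+\|$. Suppose that
\begin{enumerate}
\item $\E\,\mathrm e^{\lambda f(y)}\leq\varepsilon$ for the rows $y>M$, and $\E\,\mathrm e^{-\lambda f(y)}\leq\varepsilon$ for the rows $y<-M$;
\item $\iota\leq\varepsilon$, and $a-\mathcal T_\zeta a\geq\iota$ at every entry of the window where $a<1$.
\end{enumerate}
Then the sandpile on $\T$ stabilizes at density $\zeta$.
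\end{lemma}
\begin{proof}
Choose $\varepsilon$ with $2q^2\big(\mathrm e^{\zeta_0(\mathrm e^\lambda-1)}+\mathrm e^{\lambda q}\big)(3\varepsilon)^{q-1}\leq1/2$. We show by induction that $\|(b_r-a)_+\|\leq2\iota$. This holds for $r=0$ because $b_0\leq\mathcal T_\zeta a$. Assume it for $r$, and put $D=(b_r-a)_+$. Then $a+D=\max(a,b_r)$ is an array, and
$$b_{r+1}-a\leq E+(\mathcal T_\zeta a-a),\qquad\text{where }E=\mathcal T_\zeta(a+D)-\mathcal T_\zeta a\geq0.$$
The entries of $E$ vanish for $y<-N$. Those with a given $y\geq-N$ depend only on the row $y$. Write them $E_y(j)$, and let $\|D\|_y$ be the contribution of the row $y$ to $\|D\|$.

\emph{Case $|y|\leq M$.} A monotone coupling gives $\sum_jE_y(j)\leq q\sum_jD(y,j)=\frac12\|D\|_y\leq\iota$. By the second assumption, $b_{r+1}\leq a$ on the window. If $|x|>M$, the relation $j=y+1-x$ shows that $\mathrm w(x,j)\leq1$. So these entries contribute at most $\frac12\|D\|_y$ to $\|E\|$.

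\emph{Case $y>M$.} Here $\mathrm w(x,j)\leq2q\,\mathrm e^{\lambda j}$, since $x\leq M$ forces $j>0$. For an integer variable $X$ we have $\E\,\mathrm e^{\lambda X}=(1-\mathrm e^{-\lambda})\sum_j\mathrm e^{\lambda j}\P(X\geq j)$. The exponential moment of the row $y$ of $a+D$ is therefore at most $\varepsilon+\|D\|\leq3\varepsilon$. Applying the mean value theorem to its $q$th power, we obtain
$$\sum_j\mathrm e^{\lambda j}E_y(j)\leq q\,\E[\mathrm e^{\lambda(\eta-q)}]\,(3\varepsilon)^{q-1}\sum_j\mathrm e^{\lambda j}D(y,j).$$
The contribution to $\|E\|$ is again at most $\frac12\|D\|_y$.

\emph{Case $y<-M$.} Here $\mathrm w(x,j)\leq2q\,\mathrm e^{-\lambda j}$, since $x\geq-M$ forces $j\leq0$. The identity $\E\,\mathrm e^{-\lambda X}=(\mathrm e^\lambda-1)\sum_j\mathrm e^{-\lambda j}\P(X<j)$ gives in the same way
$$\sum_j\mathrm e^{-\lambda j}E_y(j)\leq q\,\mathrm e^{\lambda q}\varepsilon^{q-1}\sum_j\mathrm e^{-\lambda j}D(y,j),$$
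with the same conclusion.

Altogether $\|(b_{r+1}-a)_+\|\leq\frac12\|D\|+\iota\leq2\iota$. Letting $r\to\infty$, we find that $\sum_j(b_\infty(0,j)-a(0,j))_+$ is finite. So $\varphi(N)$, and hence $\varphi$, is finite, and Theorem \ref{thm:location} applies.
\end{proof}

\subsection{Growth of the odometer}

Above $\zeta_c$ the odometer is infinite, but to pass to finite graphs we need a rate. Put $\mu_r=\E\,U_r(o)$. Comparing the balls around neighboring vertices gives, for $r\geq1$,
\begin{equation}\label{eq:harmonic}
\av U_{r-1}-1\leq U_r\leq\av U_{r+1}+\eta/d.
\end{equation}
Also $-\Delta u_A\leq\eta$ on a finite set $A$, so $u_A$ is at most the Green operator of $A$ applied to $\eta$. Simple random walk leaves a ball of radius $r$ in mean time $O(r+1)$, whence $\|U_r(o)\|_2=O(r+1)$.

\begin{proposition}\label{prop:growth}
If $\zeta>\zeta_c$, then $\mu_R\geq\sqrt R$ for all large $R$.
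\end{proposition}
\begin{proof}
Suppose that $\mu_R<\sqrt R$ along a sequence $R\to\infty$. We construct a solution of \eqref{eq:free} on $\Z\times\Z$, and deduce that the sandpile stabilizes at every density $\zeta'<\zeta$, which is a contradiction. Let $\rho=\lceil\log^2R\rceil$. By the pigeonhole principle there is $r\in[R/2,R]$ with
$$\delta_R:=\mu_{r+\rho}-\mu_{r-1}=O(\rho/\sqrt R).$$

\emph{Step 1: tightness.} Let $g=U_r-\av U_r$, which is centered, and let $g'$ be its projection onto $[-1,\eta/d]$. By \eqref{eq:harmonic}, $\E|g-g'|\leq\delta_R$. Hence, at $o$,
$$U_r-\mu_r=\sum_{s<\rho}\av^s(g'-\E g')+\Big(\sum_{s<\rho}\av^s(g-g'+\E g')+\av^\rho(U_r-\mu_r)\Big).$$
By (F4), the term in large parentheses has $L^1$ norm at most $2\rho\delta_R+O(\varrho^\rho R)$, which tends to $0$.

Fix $k\geq1$. In the first sum, the terms with $s\geq k$ have total $L^2$ norm $O(\varrho^k)$, by (F4). Those with $s<k$ are bounded by $2k+\sum_vc_v\eta(v)$, where $c_v=\sum_{s<k}\av^s(o,v)$. Since $c_v\leq q/(q-1)\leq2$ and $\sum_vc_v=k$, we have $\E\exp(\sum_vc_v\eta(v))\leq\mathrm e^{4\zeta k}$. The inequalities of Chebyshev and Markov now give constants $C,c>0$ such that
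$$\limsup_{R\to\infty}\P(|U_r(o)-\mu_r|\geq x)\leq C\mathrm e^{-cx}\qquad(x\geq0).$$
The same bound holds for $U_{r+s}(o)-\mu_r$, for any fixed $s\geq0$, because $\P(U_{r+s}(o)\neq U_r(o))\leq\delta_R$.

\emph{Step 2: a solution on the whole plane.} By \eqref{eq:root}, for all $t,x\geq0$,
\begin{equation}\label{eq:cavity}
\P(f^t(x)\geq1)^d\leq\P(U_t(o)>x),\qquad\P(\eta<d)\,\P(f^t(x)\leq0)^d\leq\P(U_t(o)\leq x).
\end{equation}
The sandpile explodes, so $m=\lfloor\mu_r\rfloor\to\infty$. Along a subsequence, $\P(f^{r+s}(m+x)\geq j)$ converges to a limit $a_s(x,j)$ for all $s\geq0$ and $x,j\in\Z$. The increments of the flux lie in $\{-1,0\}$, so $a_s(x,j)\leq a_s(y,1)$ for $j\geq1$ and $a_s(x,j)\geq a_s(y,1)$ for $j\leq1$. With Step 1 and \eqref{eq:cavity}, we find $C,\lambda>0$, independent of $s$, such that
\begin{equation}\label{eq:tails}
a_s(x,j)\leq C\mathrm e^{-2\lambda y}\quad(j\geq1),\qquad1-a_s(x,j)\leq C\mathrm e^{2\lambda y}\quad(j\leq1).
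\end{equation}
Each row of $a_s$ is thus a law on $\Z$, and $a_{s+1}$ is obtained from $a_s$ by the right side of \eqref{eq:free}. The $a_s$ increase with $s$. Their limit $a$ satisfies \eqref{eq:tails} and solves \eqref{eq:free} for all $x,j\in\Z$.

\emph{Step 3: back to the sandpile.} Fix $\zeta'<\zeta$ and take $\varepsilon$ from Lemma \ref{lem:stability}. By \eqref{eq:tails}, the row $0$ of $a$ has exponential moments of orders $\pm\lambda$. Lemma \ref{lem:drift} and dominated convergence then provide an $M$ for which the first assumption of Lemma \ref{lem:stability} holds.

Restrict $a$ to the rows $x\geq-N$, with $N>M$. For $y\geq-N$ we have $\mathcal T_{\zeta'}a\leq a$. The inequality is strict whenever $a(x,j)<1$. Indeed $\sum_if_i(y)<j+q$ then has positive probability, and in the monotone coupling the Poisson variable of mean $\zeta'$ can be $0$ while that of mean $\zeta$ is large. On the window, these gaps do not depend on $N$.

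Only the entries with $y<-N$ contribute to $\iota$, and they have $j\leq0$. For such a $y$, the sum of the weights over $x\geq-N$ is $O(N\mathrm e^{-\lambda y})$. By \eqref{eq:tails},
$$\iota=O\Big(N\sum_{y<-N}\mathrm e^{\lambda y}\Big)\xrightarrow[N\to\infty]{}0.$$
For large $N$, Lemma \ref{lem:stability} shows that the sandpile stabilizes at density $\zeta'$.
\end{proof}

\section{Probabilistic consequences}

Explosion is monotone in the configuration, and $\tau_n\leq(d-1)n+1$. To prove Theorem \ref{thm:local}, it is therefore enough to show that, with Poisson chips on $G_n$, the sandpile stabilizes whp if $\zeta<\zeta_c$ and explodes whp if $\zeta>\zeta_c$.

\subsection{Theorem \ref{thm:local}: below the threshold}

By monotonicity and Lemma \ref{lem:russo}, we may assume that $\E|C(o)|<\infty$. Take $\theta$ and $\mathcal F$ from Proposition \ref{prop:gf}. Choose successively
\begin{itemize}
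\item $\gamma\leq1/2$ with $(4d+9)\gamma\log(1/\theta)\leq\theta/8$;
\item $\delta\leq\frac\theta{64}\min_{\tau\in\mathcal F}p(\tau)$ such that (F2) applies to sets of size at most $2(d+1)\delta n$;
\item $L$ with $\P(|C(o)|>L)<\delta/4$.
\end{itemize}
We shall then take $N$ large, $\varepsilon$ small, $t$ large and $n\to\infty$, in this order. We work in the configuration model, and show that the probability that the graph is simple and the sandpile explodes tends to $0$.

\medskip\noindent\emph{Step 1: approximate labels.} Put $u^0=0$ and $u^{t+1}=\lfloor\eta/d+\av u^t\rfloor$. This is the odometer of a legal sequence, which leads to $\sigma^t=\eta+\Delta u^t$. Define labels and stars as before, with $u^t$ and $\varphi^t$ in place of $u$ and $\varphi$. Here $\varphi^t$ is computed by its recursion along non-backtracking paths. These labels depend on a bounded neighborhood, and on $\T$ they almost surely agree with the true ones for large $t$.

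Let $\mathcal L_N\supset\mathcal F$ be the set of labels of positive probability with entries at most $N$. \emph{Truncate} a star by replacing $\eta$ with $\min(\eta,N)$, and every label outside $\mathcal L_N$ with a symbol $\dagger=\dagger^*$. Let $\nu_N$ be the law of the truncated true star on $\T$. An \emph{assignment} gives a truncated star to each of the $n$ vertices. It is \emph{typical} if its empirical law is within $\varepsilon$ of $\nu_N$ in total variation.

A vertex is \emph{regular} if its truncated star has $\eta<N$, contains no $\dagger$, and is a star of positive probability on $\T$. Let $X$ be the set of the other vertices. Regular vertices are stable for $\sigma^t$. We call a vertex \emph{full} if it is regular and $\sigma^t=d-1$ there. These notions depend only on the assignment.

By (F1), the following hold whp:
\begin{enumerate}
\item[(a)] the assignment given by the approximate labels is typical;
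\item[(b)] $|X|\leq\gamma\delta n/(1+dL)$;
\item[(c)] the components of full vertices of size larger than $L$ cover at most $\delta n/2$ vertices;
\item[(d)] $\sum_v(\sigma^t(v)-d+1)_+\leq\gamma\delta n$.
\end{enumerate}
For (d), note that on $\T$ the mean of $(\sigma^t(o)-d+1)_+$ tends to $0$, by dominated convergence and $\E\,u(o)<\infty$.

\medskip\noindent\emph{Step 2: an explosion produces a large forest.} Suppose that the graph is simple and connected, that (a)--(d) and (F2) hold, and that the sandpile explodes. Some legal sequence started from $\sigma^t$ then topples every vertex. Let $A$ be the set toppled so far. Let $W$ be the union of $X\cup A$ and of all components of full vertices adjacent to $X\cup A$. By (b) and (c), initially $|W|\leq\delta n$, and each toppling adds at most $\delta n$ vertices to $W$. Stop as soon as $|W|>\delta n$, so that $|W|\leq2\delta n$.

Every component of $W$ meets $X$, because the unstable vertices of $\sigma^t$ lie in $X$. The outer neighbors of $W$ are regular and not full. The regular vertices of $W$ that are not full belong to $A$. By Lemma \ref{lem:parked}, (F2) and (d), there are at most $3\gamma\delta n$ of them.

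Let $\overline W$ consist of $W$ and its outer neighbors, so $|\overline W|\leq2(d+1)\delta n$. Choose a spanning forest of $\overline W$, whose roots are the vertices of $X$, in which the outer neighbors are leaves. By (F2) and (b), at most $\gamma|\overline W|+|X|\leq(2d+3)\gamma\delta n$ edges of $\overline W$ are outside the forest. Occupy the vertices of $W\setminus X$, stop at the outer neighbors, and cut the half-edges of $W$ that are not in the forest. No forest edge has the label $\dagger$, since its lower end is regular.

We have thus obtained one pattern beyond each half-edge of $X$ whose label is not $\dagger$. These patterns are disjointly embedded, all their stars are regular, and in total they have
\begin{equation}\label{eq:bad}
m\in\big[\delta n/2,\ 2(d+1)\delta n\big]\text{ kept edges and at most }(4d+9)\gamma\delta n\text{ defects.}
\end{equation}
Call such a family of patterns a \emph{bad forest}. Its existence depends only on the assignment and on the matching.

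\medskip\noindent\emph{Step 3: bad forests are unlikely.} Fix a typical assignment, with $n_s$ vertices of star $s$ and $n_\tau$ half-edges of label $\tau$. A matching is \emph{compatible} if it joins each label $\tau$ to a label $\tau^*$. Assume that such matchings exist, and take a uniform one.

Consider $k$ prescribed disjoint pairs of half-edges with labels $\{\tau,\tau^*\}$. The probability that they are all matched is the inverse of
$$n_\tau(n_\tau-1)\cdots(n_\tau-k+1)\ \text{ if }\tau\neq\tau^*,\qquad(n_\tau-1)(n_\tau-3)\cdots(n_\tau-2k+1)\ \text{ if }\tau=\tau^*.$$
Different classes $\{\tau,\tau^*\}$ are independent. Both products are at least $(n_\tau/2\mathrm e)^k\geq(n_\tau/6)^k$. If $\tau\in\mathcal F$ and $k\leq2(d+1)\delta n$, our choice of $\delta$ gives $2k\leq\theta n_\tau/4$, and they are at least $(\mathrm e^{-\theta/2}n_\tau)^k$. For small $\varepsilon$ we also have
$$\frac{n_s}{n_\tau}\leq\mathrm e^{\theta/2}\frac{p(s)}{d\,p(\tau)}\qquad\text{for all regular $s$ and all }\tau\in\mathcal L_N.$$

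Fix the shape of a bad forest, together with the star and the number of the arrival half-edge at the end of each kept edge. Each such end can be placed in at most $n_s$ ways. By Lemma \ref{lem:markov}, the expected number of embeddings is at most the probability of the same data on $\T$, given the initial labels, times $\prod\mathrm e^{-\theta}\omega(\tau)$, where the product runs over the kept edges. Sum over the data satisfying \eqref{eq:bad}. The probability that there is a bad forest is at most
$$\mathrm e^{-\theta\delta n/2}\ \theta^{-(4d+9)\gamma\delta n}\ \prod_hZ_{\tau(h)},$$
where $h$ ranges over the half-edges of $X$ with label $\tau(h)\neq\dagger$.

The second factor is at most $\mathrm e^{\theta\delta n/8}$ by the choice of $\gamma$. So is the third, for large $N$ and small $\varepsilon$. Indeed $\log^+Z_\ell$ is integrable by Proposition \ref{prop:gf}, and the $\nu_N$-probability of not being regular tends to $0$. The probability of a bad forest is therefore at most $\mathrm e^{-\theta\delta n/4}$.

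\medskip\noindent\emph{Step 4: summing over the assignments.} Let $\ell_N$ be the truncated true label, and write $o_\varepsilon(1)$ for a quantity that tends to $0$ as $n\to\infty$ and then $\varepsilon\to0$. Given $\eta$, the number of typical assignments that agree with $\min(\eta,N)$ is at most
$$\exp\Big(n\big(H(\nu_N)-H(\min(\eta,N))+o_\varepsilon(1)\big)\Big).$$
By Stirling's formula, a uniform matching is compatible with a given one of them with probability at most
$$\mathrm e^{o(n)}\prod_\tau\Big(\frac{n_\tau}{dn}\Big)^{n_\tau/2}=\exp\Big(-n\big(\tfrac d2H(\ell_N)+o_\varepsilon(1)\big)\Big).$$
As $N\to\infty$, the three entropies converge to $H(S)$, $H(\eta)$ and $H(\ell)$. By \eqref{eq:entropy}, the product of the two bounds is at most $\mathrm e^{\theta\delta n/8}$ for large $N$, small $\varepsilon$ and large $n$. With Step 3, the probability that some typical assignment is compatible with the matching and has a bad forest is at most $\mathrm e^{-\theta\delta n/8}$. By Step 2, the sandpile on $G_n$ stabilizes whp.\qed

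\subsection{Theorem \ref{thm:local}: above the threshold}

Let $\zeta>\zeta_c$, so that $\zeta>1$ by Lemma \ref{lem:rough}. Iterating \eqref{eq:harmonic} gives $U_r\geq\av^sU_{r-s}-s$. Take $s=\lfloor r^{1/3}\rfloor$. By Proposition \ref{prop:growth}, (F4) and Chebyshev's inequality, $\P(U_r(o)\leq r^{1/4})=O(r^2\varrho^{2s})$. By \eqref{eq:cavity} there is $c>0$ such that, for large $r$,
\begin{equation}\label{eq:positive}
\P(f^r(h)\leq0)\leq\mathrm e^{-cr^{1/3}}\qquad\text{for }0\leq h\leq r^{1/4}.
\end{equation}

Fix a graph satisfying (F3), with radius $R=\lfloor\frac15\log_qn\rfloor$, and a vertex $x$. At most two of the $d\geq3$ branches of the breadth-first tree of depth $R$ at $x$ touch an edge of the ball outside that tree. Choose another branch, which is a complete $q$-ary tree. Put
$$\rho=\lceil3\log_q\log n\rceil,\qquad h=\rho^2,\qquad r=R-\rho-1,$$
and let $B$ consist of the first $\rho$ levels of the branch. Then $|B|\geq\log^2n$ for large $n$. Below the $q^\rho$ edges that leave $B$ downwards hang disjoint subtrees, which define independent copies of $f^r$. Call such an edge \emph{bad} if $f^r(h)\leq0$.

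Choose $K$ and $c'>0$ with $\E\min(\eta,K)>1+2c'$. By \eqref{eq:positive} and Hoeffding's inequality, with probability $1-o(1/n)$,
\begin{equation}\label{eq:good}
\text{at most $\log n$ edges are bad, and }\sum_{v\in B}\min(\eta(v),K)\geq(1+c')|B|.
\end{equation}
So whp \eqref{eq:good} holds for all $x$ simultaneously.

Suppose that it does and that the sandpile stabilizes. Take $x$ with $u(x)=0$, and let $\bar u_k$ be the average of $u$ over level $k$ of its branch, with $\bar u_0=0$. Since $\Delta u\leq q$, we have $\bar u_1\leq q$ and
$$q(\bar u_{k+1}-\bar u_k)\leq(\bar u_k-\bar u_{k-1})+q.$$
Hence $\bar u_k\leq qk$. The set $V=\{v\in B:u(v)\leq h\}$ therefore misses at most $q|B|/\rho=o(|B|)$ vertices of $B$.

At least $(d-2)|V|$ edges $(v,w)$ leave $V$, since $V$ spans a forest. If $w\in B$, then $u(w)-u(v)\geq1$. If the edge leaves $B$ downwards and is not bad, the least action principle gives $u(w)-u(v)\geq f^r(u(v))\geq f^r(h)\geq1$. For the at most $1+\log n$ remaining edges, $u(w)-u(v)\geq-h$. Consequently
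$$(d-1)|V|\geq\sum_{v\in V}\sigma(v)\geq\sum_{v\in V}\eta(v)+(d-2)|V|-(h+1)(1+\log n).$$
This gives $\sum_V\eta\leq(1+o(1))|B|$, whereas \eqref{eq:good} gives $\sum_V\eta\geq(1+c'-o(1))|B|$. The contradiction completes the proof of Theorem \ref{thm:local}.\qed

\subsection{Theorem \ref{thm:critical}: the critical regime}

By Theorem \ref{thm:local}, $\zeta_c\leq d-1$ is finite. It is thus enough to show that if the sandpile stabilizes at $\zeta$, it also stabilizes at $\zeta+h$ for some $h>0$. The idea is that the solution raised by one toppling has room to spare.

Take $N=0$, and write $a[k,m]=a(k,m-k)$. For the array of the sandpile, this is the probability that $\varphi(k)\geq m$. Let $a_0$ be the array associated in this way with $\tilde\varphi(k)=1+\varphi((k-1)_+)$. By \eqref{eq:phi} we have $\mathcal T_\zeta a_0\leq a_0$, so the iterates $a_s=\mathcal T_\zeta^sa_0$ decrease. We claim that for each $(k,m)$ and all large $s$,
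\begin{equation}\label{eq:strict}
\text{either }a_s[k,m]=1\text{ or }a_{s+1}[k,m]<a_s[k,m].
\end{equation}

The largest $m$ with $a_s[k,m]=1$ is non-increasing in $s$, hence eventually equal to some $n(k)\geq0$. For $m\geq1$ and large $s$, we have $a_s[k,m]<1$ if and only if
\begin{equation}\label{eq:nontrivial}
k+q\,n(m-1)<dm.
\end{equation}
Since $\min u=0$, we have $\P(\varphi(0)=0)>0$. So $a_1[0,1]<1=a_0[0,1]$ and $n(0)=0$. By induction, \eqref{eq:nontrivial} holds with $m=k$ for every $k\geq1$, and thus $n(k)<k$.

Say that row $k$ is \emph{strict at time $s$} if $a_{s+1}[k,n(k)+1]<a_s[k,n(k)+1]$. If row $m-1$ is strict at time $s$ and \eqref{eq:nontrivial} holds, then $a_{s+2}[k,m]<a_{s+1}[k,m]$. Indeed, in a monotone coupling, with positive probability the $q$ variables of row $m-1$ all equal $n(m-1)$ for $a_{s+1}$, one of them is larger for $a_s$, and $\eta=dm-1-k-q\,n(m-1)$. Row $0$ is strict at time $0$, hence at all times. For $k\geq1$, the entry $[k,n(k)+1]$ is computed from the row $n(k)<k$. By induction every row is strict at all large times, which proves \eqref{eq:strict}.

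Apply Lemma \ref{lem:stability} with $\lambda=1$ and $\zeta_0=\zeta+1$. For $y\geq1$, the exponential moment of the row $y$ of $a_s$ is at most $A(y-1)$. By Lemma \ref{lem:blocks} we can fix $M$, independently of $s$, so that the first assumption holds. Then fix $s$ such that \eqref{eq:strict} holds on the window, and put $a=a_s$. Summing row by row as in the proof of Lemma \ref{lem:stability},
$$\|(\mathcal T_{\zeta+h}a-a)_+\|\leq\|\mathcal T_{\zeta+h}a-\mathcal T_\zeta a\|=O(h)\Big(M+1+\sum_{y>M}A(y-1)^q\Big)=O(h).$$
By \eqref{eq:strict}, the second assumption holds at density $\zeta+h$ for small $h$.\qed

\subsection{Examples}\label{sec:examples}

Since $f^r(j-1)\leq\varphi^r(0)$, relation \eqref{eq:flux} gives
$$\varphi^{r+1}(0)\leq\Big(\eta-q+\sum_{i=1}^q\varphi_i^r(0)\Big)_+.$$
In other words, the sandpile is dominated by parking on the $q$-ary tree with $q$ spots per vertex. Let $\zeta<q$ and $z=q/\zeta$. The moments $\alpha_r=\E\,z^{\varphi^r(0)}$ satisfy
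$$\alpha_{r+1}\leq1+\mathrm e^{-I(\zeta)}\alpha_r^q,\qquad I(\zeta)=q\log(q/\zeta)-q+\zeta.$$
If $I(\zeta)\geq1+\log q$, then $\alpha_r\leq1+1/q$ for all $r$, and the sandpile stabilizes.

\paragraph{Large degrees.} Since $I(\zeta)\geq(q-\zeta)^2/(2q)$, we get $\zeta_c\geq q-\sqrt{2q(1+\log q)}$.

\paragraph{The stationary density.} We have $I(d/2)\geq q(\log2-\frac12)-\frac12$. At $q=25$ this bound exceeds $4.32$, while $1+\log25<4.22$, and the difference increases with $q$. Hence $\zeta_c>d/2$ for all $d\geq26$.

\section{Extensions and comments}

\subsection{Small degrees}
By Theorems \ref{thm:location} and \ref{thm:critical}, the threshold density exceeds the stationary one if and only if \eqref{eq:tutte} has a solution at $\zeta=d/2$. We have not decided this for $3\leq d\leq25$. The simulations of \cite{FLW2} indicate a strict inequality for $d=4,5$, and do not separate the two densities for $d=3$.

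\subsection{The approach to criticality}
The odometer is the increasing limit of its values at lower densities, so Theorem \ref{thm:critical} shows that $u(o)\to\infty$ as $\zeta\uparrow\zeta_c$. When $\zeta_c>d/2$, we expect this divergence to occur through infinitely many jumps, each resembling the discontinuous transition of \cite{ACCH}. We have no proof of this picture.

\subsection{Other graphs}
Above $\zeta_c$ we used only that balls of logarithmic radius contain at most one cycle. The upper bound in Theorem \ref{thm:local} therefore extends to deterministic $d$-regular graphs with this property. The lower bound uses the randomness of the graph, and we do not know whether it holds for all expanders of large girth. Both bounds rely on the tree structure, and the conjecture for $\Z^2$ remains open.

\begin{thebibliography}{99}

\bibitem{ACCH} {\sc D.~Aldous, A.~Contat, N.~Curien, and O.~H\'enard}, {\em Parking on the infinite binary tree}, arXiv:2205.15932, (2022).

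\bibitem{BS} {\sc \'A.~Backhausz and B.~Szegedy}, {\em On large-girth regular graphs and random processes on trees}, Random Structures Algorithms, 53 (2018).

\bibitem{BSV} {\sc \'A.~Backhausz, B.~Szegedy, and B.~Vir\'ag}, {\em Ramanujan graphings and correlation decay in local algorithms}, Random Structures Algorithms, 47 (2015).

\bibitem{BTW} {\sc P.~Bak, C.~Tang, and K.~Wiesenfeld}, {\em Self-organized criticality: an explanation of the $1/f$ noise}, Phys. Rev. Lett., 59 (1987).

\bibitem{BP} {\sc J.~Balogh and B.~Pittel}, {\em Bootstrap percolation on the random regular graph}, Random Structures Algorithms, 30 (2007).

\bibitem{BLS} {\sc A.~Bj\"orner, L.~Lov\'asz, and P.~Shor}, {\em Chip-firing games on graphs}, European J. Combin., 12 (1991).

\bibitem{BPS} {\sc A.~Bou-Rabee, Y.~Peres, and E.~Sava-Huss}, {\em Divisible sandpiles via random walks in random scenery}, arXiv:2604.13968, (2026).

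\bibitem{Bowen} {\sc L.~Bowen}, {\em The ergodic theory of free group actions: entropy and the $f$-invariant}, Groups Geom. Dyn., 4 (2010).

\bibitem{CCKS} {\sc A.~Coja-Oghlan, O.~Cooley, M.~Kang, and K.~Skubch}, {\em How does the core sit inside the mantle?}, Random Structures Algorithms, 51 (2017).

\bibitem{CLR} {\sc O.~Cooley, J.~Lee, and J.~B. Ravelomanana}, {\em Warning propagation: stability and subcriticality}, preprint, (2021).

\bibitem{Dhar} {\sc D.~Dhar}, {\em Self-organized critical state of sandpile automaton models}, Phys. Rev. Lett., 64 (1990).

\bibitem{DM} {\sc D.~Dhar and S.~N. Majumdar}, {\em Abelian sandpile model on the Bethe lattice}, J. Phys. A, 23 (1990).

\bibitem{DSS} {\sc D.~Dhar, P.~Shukla, and J.~P. Sethna}, {\em Zero-temperature hysteresis in the random-field Ising model on a Bethe lattice}, J. Phys. A, 30 (1997).

\bibitem{DMVZ} {\sc R.~Dickman, M.~A. Mu\~noz, A.~Vespignani, and S.~Zapperi}, {\em Paths to self-organized criticality}, Braz. J. Phys., 30 (2000).

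\bibitem{FLP} {\sc A.~Fey, L.~Levine, and Y.~Peres}, {\em Growth rates and explosions in sandpiles}, J. Stat. Phys., 138 (2010).

\bibitem{FLW1} {\sc A.~Fey, L.~Levine, and D.~B. Wilson}, {\em Driving sandpiles to criticality and beyond}, Phys. Rev. Lett., 104 (2010), 145703.

\bibitem{FLW2} {\sc A.~Fey, L.~Levine, and D.~B. Wilson}, {\em Approach to criticality in sandpiles}, Phys. Rev. E, 82 (2010), 031121.

\bibitem{FMR} {\sc A.~Fey, R.~Meester, and F.~Redig}, {\em Stabilizability and percolation in the infinite volume sandpile model}, Ann. Probab., 37 (2009).

\bibitem{HJJM} {\sc C.~Hoffman, T.~Johnson, M.~Junge, and J.~Meisel}, {\em Activated random walk exhibits self-organized criticality}, arXiv:2605.00207, (2026).

\bibitem{HLW} {\sc S.~Hoory, N.~Linial, and A.~Wigderson}, {\em Expander graphs and their applications}, Bull. Amer. Math. Soc., 43 (2006).

\bibitem{LS} {\sc E.~Lubetzky and A.~Sly}, {\em Cutoff phenomena for random walks on random regular graphs}, Duke Math. J., 153 (2010).

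\bibitem{LN} {\sc R.~Lyons and F.~Nazarov}, {\em Perfect matchings as IID factors on non-amenable groups}, European J. Combin., 32 (2011).

\bibitem{Wormald} {\sc N.~C. Wormald}, {\em Models of random regular graphs}, in Surveys in Combinatorics, Cambridge University Press, 1999.

\end{thebibliography}
\end{document}
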